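\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}

\title{A Shafarevich Theorem for Galois Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Chabauty--Kim method for relative completions cuts out a finite subset of the moduli space of curves, in every genus $g\geq 2$ and over every number field. In particular, the locally geometric Galois sections of $\M_g$ with good reduction outside a fixed finite set give rise to only finitely many $v$-adic curves, for all but finitely many places $v$. This extends Shafarevich's conjecture, proved by Faltings, from curves to Galois sections. At places of good reduction it also extends the finiteness theorem of Betts and Stix from curves to all smooth varieties with a quasi-finite map to $\M_g$.

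The proof uses the cohomology of unramified cyclic covers of large degree. We show by stationary phase that most of its eigenspaces have irreducible monodromy along any given subvariety of $\M_g$, and by reduction modulo $p^2$ that their subrepresentations cannot lie almost entirely in the Hodge filtration.
\end{abstract}

\chapter{Introduction}

The methods of Chabauty--Kim and Lawrence--Venkatesh enclose the integral points of a variety in a set of $p$-adic points defined by Galois theory. The central problem is to show that this larger set is finite.

Kantor \cite{Kantor} proposed a common framework for the two methods, based on relative completions of fundamental groups. Among the problems he left open was to apply it to the moduli space of curves, and so to Shafarevich's conjecture in its original form. We solve that problem here. The reductive quotient of the relative completion turns out to suffice, provided one enlarges the local system.

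\section{The method of Chabauty, Kim, and Kantor}

Let $\X$ be a smooth scheme over the ring of $\Sigma$-integers of a number field $F$. Let $v\notin\Sigma$ be a place above $p$, and let $\mathcal{G}$ be the completion of the geometric fundamental group relative to a $p$-adic local system of geometric origin. Path torsors give a diagram
\[
\begin{tikzcd}
\X(\OO_{F,\Sigma}) \arrow{r}\arrow{d} & \X(\OO_v)\arrow{d}\\
H^1_f(G_F,\mathcal{G})\arrow{r} & H^1_f(G_v,\mathcal{G}).
\end{tikzcd}
\]
One studies the locus of points of $\X(\OO_v)$ whose local class comes from a global one. On a curve, this locus is finite as soon as one nonzero analytic function vanishes on it.

In higher dimension there is a further difficulty. The Zariski closure $Z$ of the locus is defined only over $F_v$, and may well be transcendental. The group $G_F$ does not act on its monodromy, so one cannot repeat the argument on $Z$. Heights do not help either, because the points of the locus are not known to be algebraic. We therefore need an argument that works along an arbitrary complex subvariety of $\M_g$.

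\section{Main results}

Throughout, $\Sigma$ is the set of all places of $F$ above a finite set of places of $\Q$ that contains $\infty$, $2$, and the primes ramified in $F$. Every finite set of places is contained in such a set.

\subsection{Galois sections}

Let $g\geq 2$, and let $s$ be a section of $\pi_1(\M_{g,F})\to G_F$. We call $s$ a \emph{$\Sigma$-integral Selmer section} if, for every $w\notin\Sigma$, its restriction to $G_w$ is conjugate to the section defined by a smooth projective curve $C_w$ over $\OO_w$. Any such $C_w$ is a \emph{$w$-component} of $s$.

\begin{thm*}[Corollary \ref{mg}]
For every $v\notin\Sigma$, only finitely many isomorphism classes of curves occur as $v$-components of $\Sigma$-integral Selmer sections of $\M_g$.
\end{thm*}

Curves over $F$ with good reduction outside $\Sigma$ define such sections. The theorem thus contains the conjectures of Shafarevich and, by Parshin's construction, Mordell.

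\begin{rem}
Faltings \cite{Faltings} passes from curves to their Jacobians, but the analogous theorem for abelian varieties is false. Take an elliptic curve over $F$ without complex multiplication that is ordinary at $v$. Multiplying its Serre--Tate parameter by elements of $1+p\mathbb{Z}_p$ gives infinitely many curves over $\OO_v$ with the same adelic Tate module.
\end{rem}

\subsection{Finiteness at a finite level}

The theorem above follows from a stronger one, which involves a single local system. Suppose that a finite \'etale cover of $\X$ carries a family of genus $g$ curves whose classifying map is quasi-finite on the generic fiber. The unramified abelian covers of these curves of prime exponent at most $N$ define a local system on $\X$. It cuts out a locus $\X(\OO_v)_{\leq N}$, which we describe in Definition \ref{locus}.

\begin{thm*}[Theorem \ref{main}]
For every $v\notin\Sigma$, the set $\X(\OO_v)_{\leq N}$ is finite when $N$ is large.
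\end{thm*}

The proof runs as follows. Suppose that the loci remain infinite along a subvariety $Z$.
\begin{description}
\item[1] For most characters $\chi$ of order $N$, the monodromy of $Z$ acts irreducibly on the twisted cohomology $H^1(C,\chi)$ (Theorem \ref{scalar}).
\item[2] The period maps of the first several Frobenius conjugates of most $\chi$ are independent (Proposition \ref{monodromy} and Lemma \ref{orbits}).
\item[3] A suitable irreducible global subrepresentation meets the Hodge filtration at $v$ for a positive proportion of its characters (Corollary \ref{meets}).
\item[4] Such a subrepresentation has finitely many possible isomorphism classes. Its embedding imposes many independent conditions on the period map, but depends on boundedly many parameters. This contradicts the Ax--Schanuel theorem.
\end{description}

\subsection{Related results}

The combination of Faltings' finiteness lemma, purity, Frobenius orbits and Ax--Schanuel is due to Lawrence and Venkatesh \cite{LV}. The closest earlier theorem is that of Betts and Stix \cite{BS}. They prove finiteness of the $v$-adic image of the Selmer sections of a projective curve of genus at least two, at every finite place when $F$ has no CM subfield.

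The idea of twisting by torsion characters with long Frobenius orbits is due to Lawrence and Sawin \cite{LS}, and was developed further by Kr\"amer and Maculan \cite{KM}. Those works begin by fixing the Albanese variety with Faltings' theorem, which is not possible for Galois sections. Our use of stationary phase follows the deformations of Witten \cite{Witten} and Simpson \cite{Simpson}. The use of the obstruction to lifting Frobenius modulo $p^2$ goes back to Raynaud \cite{Raynaud}.

For the unipotent theory on curves, see Kim \cite{Kim} and the recent work of Zehavi \cite{Zehavi}. Xie--Yang \cite{XY} and Yap \cite{Yap} have reproved Shafarevich's conjecture by equidistribution, and a proof of Vojta's conjecture has been announced \cite{OpenAI}. These last three works concern algebraic points, and so do not bound the loci studied here. We use none of them.

\section{Future work}

We do not prove that Selmer sections come from curves over $F$, or that the sections themselves are finite in number. We say nothing about $v\in\Sigma$, and the level $N$ in Theorem \ref{main} is not explicit.

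\section{Notation}

We write $\OO_w$ for the integers of $F_w$ and $G_w$ for its absolute Galois group. We fix $v\notin\Sigma$ above $p$, and identifications $\bar F_v=\bar\Q_p\simeq\C$. We put $r=2g-2$. The letter $N$ always denotes a prime not dividing $pr$. The canonical bundle of a curve is $\omega$.

\chapter{Prym Local Systems and Selmer Conditions}

\section{The local systems}

Let $\X$ be smooth, separated and of finite type over $\OO_{F,\Sigma}$, with generic fiber $X$. We fix morphisms
\[
\mathcal{C}\to\X'\to\X .
\]
The second is finite \'etale of constant degree $\delta\geq1$. The first is a smooth projective family of geometrically connected curves of genus $g\geq 2$, and we assume that $\X'_F\to\M_{g,F}$ is quasi-finite.

Let $J$ be the Jacobian of $\mathcal{C}/\X'$. Let $\mathcal{C}_N\to\mathcal{C}$ be the pullback of $[N]\colon J\to J$ along the map $c\mapsto\OO(rc)\otimes\omega^{-1}$. After inverting $N$, this is fiberwise the maximal unramified abelian cover of exponent $N$. The finite \'etale group $\Gamma_N=\Res_{\X'/\X}J[N]$ acts on the local system
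\[
\mathcal{L}_N=R^1(\mathcal{C}_N/X)_*\Q_p\,/\,R^1(\mathcal{C}/X)_*\Q_p .
\]

For a profinite group $G$, a \emph{$G$-pair} $(\Gamma,V)$ is a finite $G$-module $\Gamma$ together with a continuous $\Q_p$-representation $V$ of $\Gamma\rtimes G$. The stalk of $(\Gamma_N,\mathcal{L}_N)$ at a point is such a pair. For a stalk we have
\[
V\otimes\bar\Q_p=\bigoplus_{\chi\in\Xi}V_\chi,\qquad \dim V_\chi=r .
\]
Here $\Xi$ is the set of nontrivial characters of $\Gamma\simeq J_1[N]\times\dots\times J_\delta[N]$ that factor through a single factor.

\begin{defn}\label{locus}
A $G_F$-pair is a \emph{Selmer pair of level $N$} if, for each $w\notin\Sigma$ with $w\nmid N$, its restriction to $G_w$ is isomorphic to the stalk of $(\Gamma_N,\mathcal{L}_N)$ at some $x_w\in\X(\OO_w)$. We write $\X(\OO_v)_N$ for the set of all $x_v$ that arise in this way, and put
\[
\X(\OO_v)_{\leq N}=\bigcap_{N'\leq N}\X(\OO_v)_{N'} .
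\]
\end{defn}

A class for the relative completion that comes locally from points pushes out to a Selmer pair. Adding unipotent information can therefore only shrink these loci.

Let $w\mid p$. Then $F_w/\Q_p$ is unramified and $V$ is crystalline at $w$. The module $D_w(V)=D_{\mathrm{crys}}(V|_{G_w})$ is the corresponding summand of the de Rham cohomology of $\mathcal{C}_{N,x_w}$.

Let $W\subseteq V$ be a subrepresentation of $\Gamma\rtimes G_w$. Over an unramified extension that splits $\Gamma$ and contains $\mu_N$, the filtered space $D_w(W)$ is a sum of eigenspaces $D_w(W)_\chi$. Two Frobenius operators act on it.
\begin{itemize}
\item The semilinear Frobenius $\phi$ commutes with $\Gamma$. It carries the $\chi$-eigenspace onto the $\chi^p$-eigenspace.
\item The operator $\phi_w=\phi^{[F_w:\Q_p]}$ on $D_w(W)$ is $F_w$-linear. Extended linearly, it permutes the eigenspaces as a Frobenius element of $G_w$ permutes $\Xi$.
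\end{itemize}

\section{Global constraints}

We need two standard facts about global representations.

\begin{lem}\label{faltings}
Fix $N$. Up to isomorphism, there are finitely many $G_F$-pairs $(\Gamma,W)$ with $W$ an irreducible subrepresentation of a Selmer pair $(\Gamma,V)$ of level $N$.
\end{lem}

\begin{proof}
There are finitely many $\Gamma$ by Hermite--Minkowski. As a representation of $G_F$, the space $V$ has fixed dimension and is unramified outside $\Sigma$ and $pN$. It is pure of weight one, with integral Frobenius polynomials. By Faltings' lemma \cite[Lemma 2.3]{LV} it has finitely many possible semisimplifications. So there are finitely many possibilities for an irreducible $G_F$-subrepresentation $W_0\subseteq W$. Finally, $W$ is an irreducible quotient of $\operatorname{Ind}_{G_F}^{\Gamma\rtimes G_F}W_0$.
\end{proof}

\begin{lem}\label{purity}
There is a place $v'\mid p$, depending only on our fixed choices, such that every subrepresentation $W$ of a Selmer pair satisfies
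\[
\dim\Fil^1D_v(W)+\dim\Fil^1D_{v'}(W)=\dim W .
\]
\end{lem}

\begin{proof}
The character $\det W$ of $G_F$ is crystalline above $p$ and pure of weight $\dim W$. It therefore comes from an algebraic Hecke character \cite[Chapters II--III]{Serre}. The infinity type $(n_\tau)$ of that character satisfies $n_\tau+n_{\bar\tau}=\dim W$. If $\tau\colon F\to\C\simeq\bar\Q_p$ induces $w$, then $n_\tau=\dim\Fil^1D_w(W)$. Take $\tau$ inducing $v$, and let $v'$ be the place induced by $\bar\tau$.
\end{proof}

\chapter{Hodge Theory of Twisted Cohomology}

Let $C$ be a compact Riemann surface of genus $g\geq2$, and put $T=\Hom(\pi_1C,U(1))$. For a nontrivial character $\chi\colon\pi_1C\to\C^\times$, the space $H_\chi=H^1(C,\chi)$ has dimension $r$. Write $L_\chi$ for the associated holomorphic line bundle. If $L_\chi$ is nontrivial, as it is for $\chi\in T\setminus\{1\}$, then
\[
\Fil_\chi=H^0(C,\omega\otimes L_\chi)\subset H_\chi
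\]
has dimension $g-1$.

Let $(C_t)$ be a holomorphic family over a disc, with $C_0=C$. We describe it by smooth Beltrami differentials $\mu_t=t\mu+O(t^2)$ on $C$. It gives a holomorphic family of subspaces $\Fil_\chi(t)\subset H_\chi$ for small $t$. In this chapter we assume that the family \emph{moves the Jacobian}, meaning that the symmetric form
\[
B(\alpha,\beta)=\int_C\mu\alpha\wedge\beta
\]
on $H^0(C,\omega)$ is nonzero.

\section{Irreducibility by stationary phase}

For $\alpha\in H^0(C,\omega)$, write the Hodge decomposition of the $(0,1)$-form $\mu\alpha$ as
\[
\mu\alpha=\bar\eta_\alpha+\bar\partial u_\alpha ,
\]
with $\eta_\alpha$ holomorphic and $u_\alpha$ a function of mean zero. Then $u_\alpha$ is linear in $\alpha$ and $\eta_\alpha$ is antilinear. Since $B\neq0$, the map $\alpha\mapsto\eta_\alpha$ is nonzero.

\begin{lem}\label{distinct}
There is an $\alpha$ with simple zeros at which $u_\alpha$ takes $r$ distinct values.
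\end{lem}

\begin{proof}
Suppose not. Then on some ball of forms with simple zeros there are two distinct zeros $x(\alpha)$ and $y(\alpha)$, holomorphic in $\alpha$, with $u_\alpha(x(\alpha))=u_\alpha(y(\alpha))$.

The derivative of $x$ in the direction $\beta$ is $-\beta(x)/\alpha'(x)$. At a zero of $\alpha$ we have $\bar\partial u_\alpha=-\bar\eta_\alpha$. Differentiating our identity antiholomorphically in $\alpha$ and conjugating gives
\[
\Res_x\frac{\eta_\alpha\beta}{\alpha}=\Res_y\frac{\eta_\alpha\beta}{\alpha}\qquad\text{for all }\beta\in H^0(C,\omega).
\]
If some $\beta$ vanishes at $y$ but not at $x$, it follows that $\eta_\alpha(x)=0$. Otherwise $C$ is hyperelliptic and its involution exchanges $x$ and $y$. The involution negates $\eta_\alpha\beta/\alpha$, so the two residues are opposite, hence zero. Again $\eta_\alpha(x)=0$.

The expression $\eta_{\alpha_1}(x(\alpha_2))$ is antiholomorphic in $\alpha_1$ and holomorphic in $\alpha_2$, and it vanishes on the diagonal. So it vanishes identically. Since $x$ is not constant, every $\eta_{\alpha_1}$ is zero, which is a contradiction.
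\end{proof}

Fix such an $\alpha$, with zeros $x_1,\dots,x_r$, and write $u=u_\alpha$ and $\eta=\eta_\alpha$. After multiplying $\alpha$ by a scalar, we may assume that no trajectory of the foliation $\operatorname{Im}\alpha=0$ begins and ends at a zero. Choose a unitary flat line bundle $(L,\nabla)$ such that
\begin{equation}\label{generic}
H^0(C,\omega\otimes L(-D))=0\quad\text{whenever } 0\leq D\leq\operatorname{div}\alpha \text{ and }\deg D=g-1 .
\end{equation}
This excludes only finitely many translates of the theta divisor, and it forces $L$ to be nontrivial.

Near $x_i$ choose a coordinate $z_i$ with $\int_{x_i}\alpha=-z_i^2$, and choose a unit vector in $L_{x_i}$. Evaluation at the $x_i$ then sends $L$-valued $(1,0)$-forms to $\C^r$. For $\tau\in\C$, let $E(\tau)\subset\C^r$ be the image of the space of solutions of
\begin{equation}\label{limit}
\bar\partial b-\tau\,\mu\alpha\wedge b=0 .
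\end{equation}
Outside a discrete set of $\tau$ not containing $0$, the $E(\tau)$ form a holomorphic family of subspaces of dimension $g-1$. By (\ref{generic}), each coordinate subspace $\C^I$ satisfies
\begin{equation}\label{uniform}
\dim\bigl(E(0)\cap\C^I\bigr)=\max(0,|I|-g+1).
\end{equation}

\begin{lem}\label{model}
A matrix $A$ that preserves $E(\tau)$ for all small $\tau$ is scalar.
\end{lem}

\begin{proof}
By analytic continuation, $A$ preserves $E(\tau)$ for all $\tau$ outside the discrete set. The solutions of (\ref{limit}) are the forms $e^{\tau u}b'$, where $b'$ is holomorphic for the flat unitary connection $\nabla_\tau=\nabla-\tau\bar\eta+\bar\tau\eta$.

Choose $\sigma\in\C$ such that the numbers $a_i=\operatorname{Re}(\sigma u(x_i))$ are distinct. Since $T$ is compact, there are real numbers $\rho_n\to+\infty$ for which the monodromy of $\nabla_{\rho_n\sigma}$ tends to that of $\nabla$. After unitary gauge transformations, these connections converge to $\nabla$. Hence
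\[
E(\rho_n\sigma)=\Delta_nE_n,\qquad E_n\to E(0),
\]
where $\Delta_n$ is diagonal with entries of absolute value $e^{\rho_na_i}$.

Suppose that $A$ is not diagonal. Replacing $\sigma$ by $-\sigma$ if necessary, we may assume that $m=\max\{a_j-a_i: A_{ij}\neq0\}$ is positive. A subsequence of $e^{-\rho_nm}\Delta_n^{-1}A\Delta_n$ converges to a nonzero matrix $A'$ that preserves $E(0)$. Its nonzero entries lie in positions with $a_j-a_i=m$.

So $A'$ is nilpotent, with at most one nonzero entry in each row and each column. Its image and kernel are therefore coordinate subspaces, of dimensions $k$ and $r-k$ with $0<k<r$. By (\ref{uniform}),
\[
\dim A'E(0)=\min(k,g-1)>\max(0,k-g+1)=\dim\bigl(E(0)\cap\operatorname{im}A'\bigr),
\]
which is impossible.

Thus $A$ is diagonal, and $E(0)$ is the sum of its intersections with the eigenspaces of $A$. By (\ref{uniform}), there can be only one eigenspace.
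\end{proof}

\begin{thm}\label{scalar}
For $\chi$ outside a proper real-analytic subset of $T\setminus\{1\}$, every endomorphism of $H_\chi$ that preserves $\Fil_\chi(t)$ for all small $t$ is scalar.
\end{thm}

We call the characters in this subset \emph{exceptional}.

\begin{proof}
Let $\Omega\subset\Hom(\pi_1C,\C^\times)$ be the connected open set on which $L_\chi$ is nontrivial. For each $k$, the existence of a nonscalar endomorphism preserving $\Fil_\chi(t)$ modulo $t^k$ is a closed analytic condition on $\Omega$. So the conclusion fails on a closed analytic subset of $\Omega$. Since $T\setminus\{1\}$ is connected and totally real of maximal dimension in $\Omega$, it suffices to find one $\chi\in\Omega$ for which the conclusion holds.

We take $\chi_\lambda$ to be the monodromy of $(L,\nabla+\lambda\alpha)$, for large real $\lambda$. The $L$-valued $(1,0)$-forms on $C_t$ are the forms $b+\mu_tb$, with $b$ of type $(1,0)$ on $C$. Such a form is closed for $\nabla+\lambda\alpha$ exactly when
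\[
\bar\partial b+\partial(\mu_tb)-\lambda\,\mu_t\alpha\wedge b=0 .
\]
Put $t=\tau/\lambda$. As $\lambda\to\infty$, this operator converges to the one in (\ref{limit}), in norm between Sobolev spaces and uniformly for small $\tau$. The limit is surjective, because $L$ is nontrivial. So the kernels have dimension $g-1$ and converge, uniformly on $C$, to the kernel of (\ref{limit}). In particular $\Fil_{\chi_\lambda}(\tau/\lambda)$ is holomorphic on a disc $|\tau|<\epsilon$ that does not depend on $\lambda$.

Let $\gamma_i$ be the path formed by the two trajectories from $x_i$ on which $f_i=\int_{x_i}\alpha$ is negative. Along both of them $f_i\to-\infty$, and their length in a smooth metric grows at most linearly in $|f_i|$. Trivialize $L$ along $\gamma_i$ by unitary parallel transport, and put
\[
\ell_i^\lambda(\beta)=\sqrt{\lambda/\pi}\int_{\gamma_i}e^{\lambda f_i}\beta .
\]
These integrals converge, and they vanish on $(\nabla+\lambda\alpha)$-exact forms. They define a map $\ell^\lambda\colon H_{\chi_\lambda}\to\C^r$. Orienting $\gamma_i$ by increasing $z_i$, Laplace's method gives
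\[
\ell^\lambda\bigl(\Fil_{\chi_\lambda}(\tau/\lambda)\bigr)\longrightarrow E(\tau)\qquad(|\tau|<\epsilon).
\]

By Lemma \ref{model} the spaces $E(\tau)$ span $\C^r$. So $\ell^\lambda$ is an isomorphism for large $\lambda$. Suppose the conclusion failed for a sequence $\lambda\to\infty$. We would get traceless matrices of norm one preserving $\ell^\lambda(\Fil_{\chi_\lambda}(\tau/\lambda))$ for all $|\tau|<\epsilon$. A limit of these matrices would contradict Lemma \ref{model}.
\end{proof}

\section{Independence of period maps}

For $\chi\in T\setminus\{1\}$, the derivative of $\Fil_\chi(t)$ at $t=0$ is the map $H^{1,0}_\chi\to H^{0,1}_\chi$ sending $b$ to the harmonic part of $\mu b$. Let $\Psi(\chi)$ be the square of its Hilbert--Schmidt norm for the Hodge metric.

\begin{lem}\label{psi}
The function $\Psi$ is bounded, real-analytic and nonconstant on $T\setminus\{1\}$.
\end{lem}

\begin{proof}
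It is at most $(g-1)\|\mu\|_\infty^2$. It is real-analytic because the spaces of harmonic forms have constant dimension. By duality, $\Psi(\chi)$ is the squared norm of the pairing $\int\mu b\wedge b'$ on $\Fil_\chi\times\Fil_{\chi^{-1}}$.

Let $\xi\in H^0(C,\omega)$ have norm one, and let $\chi_\epsilon$ be the monodromy of $d+\epsilon(\bar\xi-\xi)$. The space $\Fil_{\chi_\epsilon^{\pm1}}$ is defined by $\bar\partial b\pm\epsilon\bar\xi\wedge b=0$, and integrating this equation gives $\int\bar\xi\wedge b=0$. As $\epsilon\to0$, both spaces therefore converge to the hyperplane $\xi^\perp\subset H^0(C,\omega)$. Hence
\[
\Psi(\chi_\epsilon)\longrightarrow\|B|_{\xi^\perp}\|^2=\|B\|^2-2\|B(\xi,\cdot)\|^2+|B(\xi,\xi)|^2 .
\]
If this were independent of $\xi$, the polynomial $\|\xi\|^2$ in $(\xi,\bar\xi)$ would divide $B(\xi,\xi)\overline{B(\xi,\xi)}$. That polynomial is irreducible because $g\geq2$, so this would force $B=0$.
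\end{proof}

Now let $Z$ be a smooth connected complex variety mapping to $X_\C$, and let $z\in Z$. Fix a holomorphic disc through $z$ that moves the Jacobian of every component of $\mathcal{C}_z$. Each component then has its torus $T$, its exceptional set and its function $\Psi$, none of which depends on $N$. The set $\Xi$ is the disjoint union of the sets $T[N]\setminus\{1\}$. The Betti realization of $\mathcal{L}_N$ has complex fiber $H=\bigoplus_{\chi\in\Xi}H_\chi$ at $z$.

Let $G$ be the identity component of its algebraic monodromy group on $Z$. We recall three facts \cite{Deligne71,Andre}. The group $G$ is semisimple. Its Lie algebra $\mathfrak{g}$ is a sub-Hodge structure of $\operatorname{End}H$. The local period map $\Phi$ at $z$ takes values in the flag variety $\check D=G\cdot\Fil^1H$.

Each $H_\chi$ is $G$-stable, and we put $\check D_\chi=G\cdot\Fil_\chi$.

\begin{prop}\label{monodromy}
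There is a finite set $\mathcal{R}\subset\Q_{>0}$, containing $1$ and depending only on $g$, with the following properties.
\begin{description}
\item[(1)] If $\chi\in\Xi$ is not exceptional, then $H_\chi$ is irreducible under $G$. In particular, no nonzero vector lies in every member of $\check D_\chi$.
\item[(2)] Let $I\subset\Xi$ consist of non-exceptional characters. Suppose that $\Psi(\chi')\notin\mathcal{R}\Psi(\chi)$ for all distinct $\chi,\chi'\in I$. Then $\check D\to\prod_{\chi\in I}\check D_\chi$ is surjective.
\end{description}
\end{prop}

\begin{proof}
Pass to a finite \'etale cover of $Z$ on which the monodromy lies in $G$. The polarized complex variation $H_\chi$ is a direct sum of subvariations with irreducible local systems \cite[Proposition 1.13]{Deligne87}. The projectors onto these preserve $\Fil_\chi(t)$, so Theorem \ref{scalar} gives irreducibility. The intersection of the members of $\check D_\chi$ is a proper $G$-stable subspace, and so is zero. This proves (1).

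Write $\mathfrak{g}=\bigoplus\mathfrak{g}_i$ as a sum of simple ideals. The Hodge grading on $\mathfrak{g}$ is given by an element $h=\sum h_i$. If $\chi$ is not exceptional, then $H_\chi$ is a tensor product of irreducible representations of the $\mathfrak{g}_i$. By Schur's lemma, $h$ acts on it as the Hodge grading plus a scalar, so with exactly two eigenvalues.

Thus exactly one $h_i$, say with $i=i(\chi)$, acts nontrivially on $H_\chi$. Every other ideal either kills $H_\chi$ or has Hodge type $(0,0)$. In both cases it preserves $\Fil_\chi$. So $\check D_\chi$ is homogeneous under the factor $i(\chi)$, and the other factors act trivially on it. To prove (2), it is enough to show that $\chi\mapsto i(\chi)$ is injective on $I$.

Let $\theta\in\mathfrak{g}^{-1,1}$ be the derivative of $\Phi$ along our disc. Its adjoint $\theta^*=\pm\bar\theta$ lies in $\mathfrak{g}^{1,-1}$. For $i=i(\chi)$ we have
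\[
\Psi(\chi)=\operatorname{Tr}(\theta^*\theta\mid H_\chi)=c_\chi\,\kappa_i(\theta^*_i,\theta_i).
\]
Here $\kappa_i$ is the Killing form of $\mathfrak{g}_i$, and $c_\chi\in\Q_{>0}$ is the ratio of the trace form of $H_\chi$ to $\kappa_i$. There are finitely many pairs consisting of a simple Lie algebra and a nontrivial representation of dimension $r$. So $c_\chi$ lies in a finite set depending only on $g$. Take $\mathcal{R}$ to be the set of ratios of its elements.
\end{proof}

\chapter{Frobenius Orbits and Crystalline Realizations}

\section{Frobenius orbits of characters}

We will apply Proposition \ref{monodromy} to characters in a single Frobenius orbit. The next lemma supplies the hypothesis on $\Psi$.

\begin{lem}\label{orbits}
Let $A_N$ be an automorphism of $T[N]$ for each $N$. Suppose that, for each $j\geq1$, the map $A_N^j$ has no nontrivial fixed point once $N$ is large. Then for each $c>0$, the proportion of $\chi\in T[N]\setminus\{1\}$ with $\Psi(A_N\chi)=c\Psi(\chi)$ tends to zero.
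\end{lem}

\begin{proof}
Suppose that the proportion stays bounded away from zero along a sequence of $N$. Let $\Lambda$ be the character lattice of $T$. Pass to a subsequence along which, for each $(a,b)\in\Lambda^2$, the congruence
\[
a+A_N^*b\equiv0\pmod N
\]
is either eventually true or eventually false. The pairs for which it is eventually true form a saturated sublattice, since the $N$ are prime. This sublattice annihilates a connected subtorus $R\subseteq T^2$, which surjects onto both factors.

By Weyl's criterion, the graphs of the $A_N$ equidistribute in $R$. So the equation $\Psi(y)=c\Psi(x)$ holds on a subset of $R$ of positive measure. The locus in $R$ where $x\neq1$ and $y\neq1$ is connected, since its complement has codimension $2g$. By analyticity the equation holds on all of that locus.

Now compare Fourier coefficients on $R$. The constant terms give $c=1$. Since $\Psi$ is bounded and nonconstant, there is an $e>0$ for which
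\[
M=\{b\in\Lambda\setminus\{0\}:|\hat\Psi(b)|=e\}
\]
is finite and nonempty. Each $b\in M$ satisfies $b(y)=a(x)$ on $R$ for some $a\in M$. So for large $N$, the map $A_N^*$ permutes the image of $M$ in $\Lambda/N\Lambda$. Its $|M|!$-th power then has a nonzero fixed vector, contrary to the hypothesis.
\end{proof}

\section{Subobjects of the Hodge filtration}

When $v'\neq v$, Lemma \ref{purity} allows a subrepresentation to miss the Hodge filtration at $v$ and to lie inside it at $v'$. We rule this out by a local argument.

Let $C$ be a smooth projective curve of genus $g\geq2$ over the Witt ring of $k=\bar{\mathbb{F}}_p$, with $p$ odd. Let $C_N$ be its maximal unramified abelian cover of exponent $N$. Write $H_\chi$ and $\Fil_\chi$ for the eigenspaces in $H^1_{\mathrm{dR}}(C_N)$ and in its Hodge filtration.

\begin{prop}\label{crystalline}
For all but $O(N^{2g-2})$ characters $\chi$, there is no nonzero $s\in H_\chi[1/p]$ with
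\[
\phi^j(s)\in\Fil_{\chi^{p^j}}[1/p]\qquad(0\leq j\leq g-1).
\]
The implied constant depends only on $C$ modulo $p^2$.
\end{prop}

\begin{proof}
The map $\phi/p$ is integral on $\Fil^1$. Its reduction modulo $p$ is computed by the \v{C}ech cocycle of Deligne and Illusie \cite[\S2]{DI}, which we recall. Choose lifts $\Fr_i$ of Frobenius modulo $p^2$ on an affine cover of $C$. They give maps
\[
\zeta_i=d\!\Fr_i/p\colon\Fr^*\omega\to\omega,\qquad h_{ij}=(\Fr_j^*-\Fr_i^*)/p\colon\Fr^*\omega\to\OO
\]
on the special fiber. The lifts extend uniquely to the \'etale cover $C_N$.

Let $J$ be the Jacobian of $C_k$, and let $L\in J[N]$ be the line bundle attached to $\chi$. On the $\chi$-eigenspace, the reduction of $\phi/p$ is the $p$-linear map
\[
\phi_L\colon H^0(\omega\otimes L)\to H^1_{\mathrm{dR}}(C_k,L^p),\qquad s\mapsto(\zeta_i\Fr^*s,\ h_{ij}\Fr^*s),
\]
where $L^p=\Fr^*L$ has its canonical connection.

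This formula makes sense for every $L\in J(k)$. The map is injective, since the Cartier operator is a left inverse. If $L^p$ is nontrivial, its target contains $H^0(\omega\otimes L^p)$. For $L\notin J[p^g]$ we may thus define a decreasing sequence of subspaces, for $0\leq j\leq g-1$, by
\[
K_0(L)=H^0(\omega\otimes L),\qquad K_{j+1}(L)=\phi_L^{-1}\bigl(K_j(L^p)\bigr).
\]

A vector $s$ as in the statement, scaled to be primitive, reduces to a nonzero element of $K_{g-1}(L)$. By B\'ezout's theorem, a proper closed subset of $J$ contains $O(N^{2g-2})$ points of $J[N]$. So it suffices to prove that $K_{g-1}(L)=0$ for general $L$.

We work on $J$ minus a finite set, which does not affect first Chern classes because $g\geq2$. Let $\mathcal{P}$ be a Poincar\'e bundle normalized at a point of $C_k$. It defines bundles $\mathcal{F}$ and $\mathcal{H}$ with fibers $H^0(\omega\otimes L)$ and $H^1_{\mathrm{dR}}(L^p)$, and $[p]^*\mathcal{F}$ is a subbundle of $\mathcal{H}$. Applied to $\mathcal{P}$, the formula for $\phi_L$ gives an injection $\Fr^*\mathcal{F}\to\mathcal{H}$, where $\Fr$ is now the absolute Frobenius of $J$.

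By induction, the $K_j(L)$ are, up to Frobenius twist, the general fibers of saturated subsheaves $\mathcal{K}_j\subseteq(\Fr^j)^*\mathcal{F}$. Indeed, $\mathcal{K}_{j+1}$ is the kernel of
\[
(\Fr^{j+1})^*\mathcal{F}\longrightarrow(\Fr^j)^*\mathcal{H}/[p]^*\mathcal{K}_j .
\]
The sheaf $\mathcal{K}_0$ has rank $g-1$. It therefore suffices to show that the rank drops at each step while it is positive.

Suppose that $\mathcal{K}_j$ and $\mathcal{K}_{j+1}$ have the same rank $\rho>0$. Then $\mathcal{K}_{j+1}=\Fr^*\mathcal{K}_j$, and we obtain an injection
\[
\Fr^*\mathcal{K}_j\hookrightarrow[p]^*\mathcal{K}_j
\]
of sheaves of the same rank. Taking degrees with respect to an ample class gives $p\deg\mathcal{K}_j\leq p^2\deg\mathcal{K}_j$. So $\deg\mathcal{K}_j\geq0$.

On the other hand, evaluation at general points $y_1,\dots,y_\rho\in C_k$ gives a nonzero map
\[
\det\mathcal{K}_j\longrightarrow(\mathcal{P}_{y_1}\otimes\dots\otimes\mathcal{P}_{y_\rho})^{\otimes p^j}.
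\]
The target has degree zero, so this map is an isomorphism. But the isomorphism class of the target varies with the $y_i$. This is a contradiction.
\end{proof}

Let $(\Gamma,V)$ be a Selmer pair of level $N$. We call $\chi\in\Xi$ \emph{degenerate} if it is one of the characters excluded in Proposition \ref{crystalline} for the curves above $x_{v'}$. The set $\X(\OO_{v'}/p^2)$ is finite. So the proportion of degenerate characters tends to zero as $N\to\infty$, uniformly in the Selmer pair.

Let $O\subseteq\Xi$ be an orbit of the group generated by $G_F$ and $\chi\mapsto\chi^p$. Then $\bigoplus_{\chi\in O}V_\chi$ descends to a subrepresentation $V_O\subseteq V$. Every character of $O$ occurs in every nonzero subrepresentation of $V_O$.

\begin{cor}\label{meets}
Suppose that at most half of the characters in $O$ are degenerate. Let $W\subseteq V_O$ be a nonzero subrepresentation. Then $\Fil^1D_v(W)_\chi\neq0$ for at least $|O|/(2g^2)$ characters $\chi\in O$.
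\end{cor}

\begin{proof}
Let $\chi\in O$ be nondegenerate. By Proposition \ref{crystalline}, the eigenspace of $D_{v'}(W)$ at one of $\chi,\chi^p,\dots,\chi^{p^{g-1}}$ is not contained in $\Fil^1$. So at least $|O|/(2g)$ eigenspaces are not contained in $\Fil^1$. Lemma \ref{purity} gives $\dim\Fil^1D_v(W)\geq|O|/(2g)$. Each character contributes at most $g-1$ to this dimension.
\end{proof}

\chapter{Applications to Fundamental Groups}

\section{$p$-adic period mappings}

We use the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theorem 1.1]{BT} in the following form; compare \cite[\S9]{LV}.

\begin{thm}[Bakker--Tsimerman]\label{as}
Let $Z$ be a smooth connected complex variety with a polarized integral variation of Hodge structure. Let $\check D$ be the orbit of the Hodge filtration under the connected algebraic monodromy group, and let $\Phi\colon(Z,z)\to\check D$ be the local period map. If $Q\subset\check D$ is a closed subvariety of codimension at least $\dim Z$, then no irreducible analytic germ of positive dimension in $\Phi^{-1}(Q)$ is Zariski dense in $Z$.
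\end{thm}

Let $U\subseteq\X(\OO_v)$ be a residue disc, and let $z\in U$. All points of $U$ have the same stalk $\Gamma$ of $\Gamma_N$. The Gauss--Manin connection identifies the modules $D_v(\mathcal{L}_{N,x})$ for $x\in U$, compatibly with $\phi_v$ and $\Gamma$.

Since $p$ is odd and unramified, $U$ is the set of $F_v$-points of a closed polydisc $\mathbb{D}$ on which this parallel transport converges. The Hodge filtration thus defines a rigid-analytic period map $\Phi_v$ on $\mathbb{D}$. Under $\bar\Q_p\simeq\C$, its Taylor expansion at $z$ is that of the complex period map. For these facts see \cite[\S3]{LV}.

\begin{thm}\label{main}
The set $\X(\OO_v)_{\leq N}$ is finite for all sufficiently large $N$.
\end{thm}

\begin{proof}
Suppose not. Then there are distinct points $x_1,x_2,\dots$ in a single residue disc $U$ such that, for each $N$, almost all $x_i$ lie in $\X(\OO_v)_N$.

\emph{The subvariety.} Let $Y\subseteq\mathbb{D}$ be minimal among the closed analytic subsets containing infinitely many $x_i$, and discard the $x_i$ outside $Y$. Then $Y$ is irreducible of positive dimension, and every infinite subset of the $x_i$ is dense in $Y$ for the analytic Zariski topology. Let $Z$ be the Zariski closure of $Y$ in $X_{F_v}$.

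By Torelli's theorem, $\X'_F\to\mathcal{A}_g$ is quasi-finite. So on a dense open subset of $Z$, every nonzero tangent vector moves the Jacobian of every component of the fiber of $\mathcal{C}$. Choose $z$ among the $x_i$, lying in this open set and smooth on both $Y$ and $Z$. In particular $Z$ is geometrically irreducible.

We apply Proposition \ref{monodromy} to the smooth locus of $Z_\C$ and an embedded disc through $z$. For every $N$ we have $\Phi_v(Y)\subseteq\check D$, since this holds formally at $z$ and $Y$ is irreducible.

\emph{The level.} Let $A$ be the $\delta!$-th power of a Frobenius element at $v$, acting on $\Xi$. It preserves each $T[N]\setminus\{1\}$. It satisfies the hypothesis of Lemma \ref{orbits}, because a Jacobian over a finite field has finitely many rational points. Put
\[
n=r^2+\dim Z,\qquad m=4g^2n .
\]
Call $\chi\in\Xi$ \emph{good} if none of $\chi,A\chi,\dots,A^{m-1}\chi$ is exceptional, and
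\[
\Psi(A^j\chi)\notin\mathcal{R}\,\Psi(A^{j'}\chi)\qquad(0\leq j,j'<m,\ j\neq j').
\]
These $m$ characters are then distinct.

The closure of the exceptional set has measure zero in $T$. By this and Lemma \ref{orbits}, the proportion of good characters tends to one. Fix $N$ so large that, for every Selmer pair of level $N$ with $x_v\in U$, the characters that are degenerate or not good make up less than $1/(4g^2)$ of $\Xi$.

\emph{The subrepresentation.} For each $x_i\in\X(\OO_v)_N$, choose a Selmer pair giving rise to it. Choose an orbit $O$ in which the characters that are degenerate or not good have proportion less than $1/(4g^2)$. Let $W\subseteq V_O$ be irreducible, and put
\[
I_0=\{\chi\in O:\Fil^1D_v(W)_\chi\neq0\}.
\]
By Corollary \ref{meets}, the number of $0\leq j<m$ with $A^j\chi\in I_0$ has average at least $2n$ over $\chi\in O$. The characters that are not good contribute less than $n$ to this average. So there is a good $\chi$ for which $I_0$ contains $n$ of the characters $A^j\chi$. Call this set of $n$ characters $I$.

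By Lemma \ref{faltings}, there are finitely many possibilities for $I$ and for $W$ as a representation of $\Gamma\rtimes G_v$. After discarding more of the $x_i$, we may assume that both are independent of $i$.

\emph{The contradiction.} Put $D=D_v(W)\otimes\bar\Q_p$, and identify $D_v(\mathcal{L}_{N,z})\otimes\bar\Q_p$ with $H$. For each $\chi\in I$, choose a nonzero vector $e_\chi\in\Fil^1D_\chi$.

Let $\mathcal{I}$ be the variety of injective linear maps $\iota\colon D\to H$ that commute with $\Gamma$ and $\phi_v$. The characters in $I$ lie in one orbit of $\phi_v$. So the tuple $(\iota(e_\chi))_{\chi\in I}$ is a linear function of the restriction of $\iota$ to a single eigenspace. Hence these tuples form a set of dimension at most $r^2$. Put
\[
Q_0=\Bigl\{(E_\chi)\in\prod_{\chi\in I}\check D_\chi:\ \text{there is }\iota\in\mathcal{I}\text{ with }\iota(e_\chi)\in E_\chi\text{ for all }\chi\in I\Bigr\}.
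\]
For a fixed tuple, each of the $n$ conditions defines a proper closed subset of the corresponding factor, by Proposition \ref{monodromy}(1). Therefore $Q_0$ has codimension at least $n-r^2=\dim Z$.

By Proposition \ref{monodromy}(2), the map $\check D\to\prod_I\check D_\chi$ is an equivariant surjection of homogeneous spaces. So the preimage $Q\subset\check D$ of the closure of $Q_0$ also has codimension at least $\dim Z$.

For each $i$, the inclusion $W\subseteq\mathcal{L}_{N,x_i}$ gives an $\iota\in\mathcal{I}$ that sends $\Fil^1D$ into $\Phi_v(x_i)$. Hence $\Phi_v(x_i)\in Q$ for all $i$, and so $\Phi_v(Y)\subseteq Q$.

It follows that the completion of the complex analytic germ $\Phi^{-1}(Q)$ at $z$ contains the formal germ of $Y$. That formal germ is smooth, has positive dimension, and is Zariski dense in $Z$. So some irreducible component of $\Phi^{-1}(Q)$ has positive dimension and is Zariski dense in $Z$. This contradicts Theorem \ref{as}.
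\end{proof}

\section{Galois sections}

Suppose that $X$ is geometrically connected. A section of $\pi_1(X)\to G_F$ is a \emph{$\Sigma$-integral Selmer section} if, at each $w\notin\Sigma$, it is conjugate to the section of a point $x_w\in\X(\OO_w)$.

\begin{cor}\label{sections}
Only finitely many points $x_v\in\X(\OO_v)$ arise from $\Sigma$-integral Selmer sections of $X$.
\end{cor}

\begin{proof}
The pullback of $(\Gamma_N,\mathcal{L}_N)$ along such a section is a Selmer pair. So $x_v\in\X(\OO_v)_N$ for every $N$, and Theorem \ref{main} applies.
\end{proof}

An adelic point that survives descent along all torsors under finite groups comes from a section \cite{HS}. So the $\Sigma$-integral finite descent set of $\X$ also has finite image in $\X(\OO_v)$.

\begin{cor}\label{mg}
For $g\geq2$ and $v\notin\Sigma$, only finitely many isomorphism classes of curves occur as $v$-components of $\Sigma$-integral Selmer sections of $\M_g$.
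\end{cor}

\begin{proof}
Such a section pulls back the $4$-torsion of the universal Jacobian to a $G_F$-module $M$ of order $4^{2g}$, unramified outside $\Sigma$. There are finitely many such $M$.

Let $\X_M$ be the moduli space of smooth genus $g$ curves with an isomorphism $J[4]\simeq M$. It is a smooth separated scheme of finite type over $\OO_{F,\Sigma}$, and its universal curve has quasi-finite classifying map. Each $w$-component of the section lifts to $\X_M(\OO_w)$.

The sheaves $\Gamma_N$ and $\mathcal{L}_N$ are already defined on $\M_g$, so the section gives a Selmer pair for $\X_M$ at every level. Hence the lift of a $v$-component lies in every $\X_M(\OO_v)_{\leq N}$, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}
Applied to actual curves over $F$ with good reduction outside $\Sigma$, the corollary gives finitely many isomorphism classes over $\bar F$. Each class contains finitely many twists with good reduction outside $\Sigma$, by Hermite--Minkowski. This recovers Shafarevich's conjecture for curves without heights and without the Tate conjecture.
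\end{rem}

\renewcommand{\bibname}{References}
\end{document}
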